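# The ground state of heavy atoms and molecules, pointwise from the nuclei to the Thomas–Fermi scale

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the many-body ground state density of large neutral atoms and molecules pointwise, with uniformly small relative error, from the nuclei out to the Thomas–Fermi scale. The kinetic energy may be nonrelativistic or of Chandrasekhar type, up to and including the critical coupling. On the scale of the local wavelength, all reduced density matrices converge to those of a filled Fermi sea, which is hydrogenic at a nucleus and free elsewhere. We also prove the conjecture of Frank and Merz on the relativistic hydrogenic density at zero and at infinity.

## 1. Results

### Setting

Fix distinct points $r_1,\dots,r_M\in\mathbb R^3$, numbers $z_\alpha>0$ with $\max_\alpha z_\alpha=1$, and $\kappa\in[0,2/\pi]$. In atomic units the nuclei have charges $Zz_\alpha$ and positions $Z^{-1/3}r_\alpha$, and the speed of light is $Z/\kappa$. There are $N=Z\sum z_\alpha\in\mathbb N$ electrons. For $\kappa>2/\pi$ the energy is unbounded below.

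We measure lengths in units of $Z^{-1}$ and energies in units of $Z^2$. Put $L=Z^{2/3}$, $R_\alpha=Lr_\alpha$ and $p=-i\nabla$. The Hamiltonian on $\mathcal H_n=\bigwedge^nL^2(\mathbb R^3\times\{1,2\})$ is
$$H_n=\sum_{j=1}^nh_j+\frac1Z\sum_{i<j}\frac1{|x_i-x_j|},\qquad h=T-V,\qquad V=\sum_\alpha V_\alpha,\quad V_\alpha=\frac{z_\alpha}{|x-R_\alpha|}.$$
Here $T=T_\kappa=\sqrt{\kappa^{-2}p^2+\kappa^{-4}}-\kappa^{-2}$ and $T_0=p^2/2$. All operators are Friedrichs extensions. Let $E_n=\inf\operatorname{spec}H_n$.

Let $\psi$ be any normalized ground state of $H_N$ (one exists; see the Appendix), and let $\rho_Z$ be its spin-summed density. We show below that $\rho_Z$ is continuous away from the nuclei, and everywhere if $\kappa=0$.

The Thomas–Fermi density $\varrho^{\rm TF}$ solves
$$\varrho^{\rm TF}=\frac{(2\phi)^{3/2}}{3\pi^2},\qquad \phi=\sum_\alpha\frac{z_\alpha}{|x-r_\alpha|}-u,\qquad u=\varrho^{\rm TF}*|x|^{-1}.$$
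It is integrable, $\phi>0$, and $u$ is continuous and vanishes at infinity [LS]. In our units we set
$$U(x)=L^{-1}u(x/L),\qquad \rho_Z^{\rm TF}=\frac{(2(V-U))^{3/2}}{3\pi^2}.$$

The hydrogenic density is $\rho^H_\kappa=2\sum_n|\varphi_n|^2$, summed over an orthonormal basis of the negative-energy eigenfunctions of $T_\kappa-|x|^{-1}$. Its ratio to its semiclassical approximation is
$$G_\kappa(x)=3\pi^2(|x|/2)^{3/2}\rho^H_\kappa(x).$$
Let $\eta(\kappa)\in[0,1]$ solve $(1-\eta)\tan(\pi\eta/2)=\kappa$, with $\eta(2/\pi)=1$, and put $\eta_\alpha=\eta(\kappa z_\alpha)$. Finally, define
$$d(x)=\min_\alpha|x-R_\alpha|,\quad \ell=\sqrt{1+d},\quad w(x)=\max\{1,\max_\alpha|x-R_\alpha|^{-\eta_\alpha}\},\quad m=w^2\ell^{-3}.$$
The length $\ell(x)$ is the local wavelength. Constants $c,C$ and error terms $o(1)$, as $Z\to\infty$, do not depend on the choice of $\psi$. Throughout, $Z$ is large.

### Theorems

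**Theorem 1 (pointwise density).** We have $\rho_Z\le Cm$ on $\mathbb R^3$. For every $R<\infty$,
$$\sup_{|x|\le RL,\ d(x)>0}\left|\frac{\rho_Z(x)}{\rho_Z^{\rm TF}(x)\prod_\alpha G_{\kappa z_\alpha}\big(z_\alpha(x-R_\alpha)\big)}-1\right|\longrightarrow0 .$$

For an atom, in atomic units, the theorem says that the density equals
$$(1+o(1))\,Z^3\rho_\kappa^H(Zx)\,\mathsf s(Z^{1/3}x)^{3/2}\qquad\text{uniformly for }0<|x|\le RZ^{-1/3},$$
where $\mathsf s(x)=|x|\phi(x)$ is the Thomas–Fermi screening function. In particular, the density of a Schrödinger atom at its nucleus is $(2\zeta(3)/\pi+o(1))Z^3$.

To describe the state itself, choose centres $v=v_Z$ along any sequence $Z\to\infty$, and write $x=v+\ell(v)\xi$. There are two cases.

- **Core:** $v=R_\alpha$. Put $h_\infty=T-z_\alpha/|\xi|$ and $w_\infty(\xi)=\max\{1,|\xi|^{-\eta_\alpha}\}$.
- **Bulk:** $|v|=O(L)$, $d(v)\to\infty$ and $\ell(v)^2(V-U)(v)\to\mu$. Put $h_\infty=p^2/2-\mu$ and $w_\infty=1$.

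Let $P=1_{(-\infty,0)}(h_\infty)$, acting trivially on spin. Let $\gamma_Z^{(k)}$ be the $k$-particle density matrix of $\psi$, of trace $N!/(N-k)!$, transferred unitarily to the variable $\xi$. Bold variables include spin.

**Theorem 2 (local limit).** In both cases the following hold.

(a) Uniformly for bounded $\xi,\xi'$ (nonzero in the relativistic core case),
$$\gamma_Z^{(1)}(\boldsymbol\xi,\boldsymbol\xi')=P(\boldsymbol\xi,\boldsymbol\xi')+o(1)\,w_\infty(\xi)w_\infty(\xi').$$

(b) For every $k$ and real $\chi\in C_c^\infty(\mathbb R^3)$,
$$\chi^{\otimes k}\Big(\gamma_Z^{(k)}-\det\big[P(\boldsymbol\xi_i,\boldsymbol\xi_j')\big]_{i,j\le k}\Big)\chi^{\otimes k}\to0\quad\text{in trace norm.}$$

**Theorem 3 (hydrogenic density).** For $0\le\kappa\le2/\pi$, the function $\rho^H_\kappa$ is positive and continuous on $\mathbb R^3\setminus\{0\}$. Moreover,
$$\lim_{|x|\to\infty}|x|^{3/2}\rho^H_\kappa(x)=\frac{2^{3/2}}{3\pi^2},\qquad \lim_{x\to0}|x|^{2\eta(\kappa)}\rho_\kappa^H(x)\ \text{ exists in }(0,\infty).$$

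### Previous results and what is new

*Thomas–Fermi scale.* Lieb and Simon [LS] proved weak convergence of the density. Ivrii [I2] gave quantitative $L^p$ estimates for $p<\infty$. His nonrelativistic pointwise upper bound [I1] is of order $Z^{112/45}$ at distance $Z^{-1/3}$, in atomic units, whereas the true order is $Z^2$.

*Hydrogenic scale, $\kappa=0$.* Lieb's strong Scott conjecture [L] predicts convergence to $\rho^H_0$. Iantchenko, Lieb and Siedentop [ILS] proved it for averages over spheres of positive radius. See [Ia] for intermediate scales and [IS] for the one-particle density matrix. At the nucleus itself, upper bounds of order $Z^3$ were known; see the review [FMS].

*Hydrogenic scale, $\kappa>0$.* Frank, Merz, Siedentop and Simon [FMSS] proved convergence against radial test functions for atoms with $\kappa<2/\pi$. Ivrii [I3] gave quantitative integral estimates, also for molecules.

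*The hydrogenic density.* The case $\kappa=0$ of Theorem 3 is due to Heilmann and Lieb [HL]. The relativistic density is a principal motivation for the heat kernel bounds of Bogdan, Jakubowski and Merz [BJM]. Frank and Merz [FM] recently proved upper bounds of the orders in Theorem 3. The matching lower bound at zero for $\kappa<2/\pi$ is in [JKS]. Both limits in Theorem 3 are conjectured in [FM, Remark 1.2(d)], and the first is posed as an open problem in [FMSS].

To my knowledge, the sharp pointwise bound, the pointwise Thomas–Fermi law, the limit at the nucleus and the bulk local limit are new even for $\kappa=0$. For $\kappa>0$ we also obtain the pointwise strong Scott conjecture, including its singularity and the critical coupling. Related local Weyl laws are known for free fermions [DL] and in Hartree–Fock theory [N]. We give no convergence rate, and we do not describe the outer region $|x|\gg L$.

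### Method

Earlier proofs perturb the Hamiltonian and compare total energies. We use instead that removing an electron cannot lower the energy, and adding one can lower it only slightly. After rescaling, these two conditions force the state to be the Fermi sea. The corresponding characterization for noninteracting systems is classical [BR]. Heat kernel bounds then give pointwise control. Only the leading order of the total energy is needed.

## 2. Preliminaries

**Weights.** Put $B_v=B(v,\ell(v))$ and $\omega_v(x)=(1+|x-v|/\ell(v))^{-4}$. Since $\ell\ge1$ and $\ell^2$ is 1-Lipschitz,
$$(\ell(x)/\ell(v))^{\pm1}\le1+|x-v|/\ell(v).\tag{2.1}$$
We also have
$$\int_{|x-v|\ge\Lambda\ell(v)}\omega_v\,m\,dx\le\frac C{1+\Lambda}\qquad(\Lambda\ge0),\tag{2.2}$$
$$\omega_v(x)\le C\int\omega_v(y)\,1_{B_y}(x)\,\ell(y)^{-3}\,dy.\tag{2.3}$$
For (2.2), let $A=\{d<\max(1,d(v)/2)\}$. Off $A$ we have $m\le C\ell(v)^{-3}$. On $A$ we have $1+|x-v|/\ell(v)\ge c\ell(v)$, while $\int_Am\le C\ell(v)^3$. For (2.3), restrict the integral to $|y-x|\le\ell(x)/2$ and use (2.1).

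**Localization.** For $\kappa>0$ the quadratic form of $T$ is
$$T[f]=\tfrac12\iint\nu(x-y)|f(x)-f(y)|^2,\qquad \nu(x)=\frac{K_2(|x|/\kappa)}{2\pi^2\kappa^3|x|^2},$$
with $\int|x|^2\nu=3$ and $\nu\le C|x|^{-5}$. Expanding squares gives, for real bounded Lipschitz $\chi$,
$$\big|h[\chi f]-\operatorname{Re}h[\chi^2f,f]\big|\le\tfrac12\iint\nu(x-y)(\chi(x)-\chi(y))^2|f(x)f(y)|\le\int\Gamma_\chi|f|^2.\tag{2.4}$$
Here $\Gamma_\chi(x)=\frac12\int\nu(x-y)(\chi(x)-\chi(y))^2dy\le\frac32\|\nabla\chi\|_\infty^2$. For $\kappa=0$ the outer inequality holds with $\Gamma_\chi=|\nabla\chi|^2/2$.

The critical hydrogen inequality of [SSS] gives $|p|-\frac2{\pi|x|}\ge c|p|^{1/2}-C$. Applying (2.4) to a partition of unity separating the nuclei, we get
$$h\ge c|p|^{1/2}-C.\tag{2.5}$$
Thus the form domain of $h$ embeds in $H^{1/4}\subset L^{12/5}$, uniformly in $Z$. Applying (2.4) to $\chi$ and $(1+\|\chi\|_\infty^2-\chi^2)^{1/2}$ shows that multiplication by $\chi$ is bounded in the form norm. So (2.4) holds on the whole form domain.

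**Many-body notation.** We regard $H_n$ as the restriction of the form sum $\widetilde H_n$ of $\sum h_j$ and the repulsion on the full tensor product. The Appendix justifies this and shows that
$$E_n\le E_{n-1}.\tag{2.6}$$

Let $0\le\chi^{\rm out}\le1$ be smooth, zero on $B(0,1)$ and one outside $B(0,2)$. Let $\Lambda\ge2\max|R_\alpha|$ and let $\varphi\in\operatorname{dom}H_n$ be normalized. Use (2.4) in $x_1$ and drop the kinetic energy and repulsion of the first electron. This gives
$$(E_{n-1}-E_n-C/\Lambda)\,\|\chi^{\rm out}(x_1/\Lambda)\varphi\|^2\le\|(H_n-E_n)\varphi\|+C\Lambda^{-2}.\tag{2.7}$$

View $\Psi_k=\sqrt{N!/(N-k)!}\,\psi$ as a function of $X=(x_1,\dots,x_k)$ with values in $(\mathbb C^2)^{\otimes k}\otimes\mathcal H_{N-k}$. Put $\rho^{(k)}(X)=\|\Psi_k(X)\|^2$ and $\Psi=\Psi_1$, so that $\rho^{(1)}=\rho_Z$. We write $a(f)$ and $a^*(f)$ for the annihilation and creation operators, which have norm $\|f\|$.

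Let $\mathbb E$ denote expectation with respect to $|\psi|^2$, and let $\|Y\|_{(k)}=(\mathbb E|Y|^k)^{1/k}$. Put $\mathcal N(g)=\sum_jg(x_j)$ and $\mathcal N_v=\mathcal N(1_{B_v})$.

## 3. The number of electrons in one wavelength

**Lemma 4.** For every $k\in\mathbb N$ we have $\sup_v\|\mathcal N(\omega_v)\|_{(k)}\le C_k$.

*Proof.* Fix a real $\chi\in C_c^\infty$. Put $\ell=\ell(v)$, $\chi_v=\chi((\cdot-v)/\ell)$ and $\Xi=\chi_v^{\otimes k}\Psi_k$. The bounds on $\nu$ give $\chi_v^2+\ell^2\Gamma_{\chi_v}\le C\omega_v$.

By (2.6), $\widetilde H_N-E_N\ge\sum_{i\le k}h_i$ on functions antisymmetric in the last $N-k$ variables. Test the eigenvalue equation with $(\chi_v^2)^{\otimes k}\Psi_k$ and use (2.4):
$$\ell^2\sum_{i\le k}h_i[\Xi]\le C\int\omega_v^{\otimes k}\rho^{(k)}\le C\,\mathbb E\,\mathcal N(\omega_v)^k.$$

On functions of the form $\chi_vf$ we have $\ell^2h\ge c|\ell p|^{1/2}-C$. Indeed, if $d(v)$ is large, then $V\le C\ell^{-2}$ on $\operatorname{supp}\chi_v$, and $\ell^2T(p)\ge T(\ell p)$. Otherwise $\ell\le C$, and (2.5) applies. Hence
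$$\|\Xi\|^2+\sum_{i\le k}\langle\Xi,|\ell p_i|^{1/2}\Xi\rangle\le C_{k,\chi}\,\mathbb E\,\mathcal N(\omega_v)^k.\tag{3.1}$$

For a positive trace class one-body operator $B$, expansion in eigenvectors and $\|a(f)\|=\|f\|$ give $\langle\Psi_k,B^{\otimes k}\Psi_k\rangle\le(\operatorname{Tr}B)^k$. Apply this to $B=\chi_v\Pi\chi_v$, where $\Pi=1(|\ell p|\le\Lambda)$, so that $\operatorname{Tr}B=C\Lambda^3$. Since $1\le\Pi^{\otimes k}+\Lambda^{-1/2}\sum_i|\ell p_i|^{1/2}$,
$$\|\Xi\|^2\le C\Lambda^{3k}+C\Lambda^{-1/2}\,\mathbb E\,\mathcal N(\omega_v)^k.$$

Now take $\chi=1$ on the unit ball. Then
$$\|\Xi\|^2\ge\mathbb E\big[\mathcal N_v(\mathcal N_v-1)\cdots(\mathcal N_v-k+1)\big]\ge2^{-k}\,\mathbb E\,\mathcal N_v^k-k^k.$$
Let $S=\sup_v\|\mathcal N_v\|_{(k)}\le N$. By (2.3), Minkowski's inequality and (2.2), $\|\mathcal N(\omega_v)\|_{(k)}\le CS$. Therefore $S^k\le C+C\Lambda^{3k}+C\Lambda^{-1/2}S^k$. Choosing $\Lambda$ large proves the lemma. ∎

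## 4. Heat kernel estimates

For $0\le Y\le V$, let $q_t^Y(x,y)$ be the Feynman–Kac kernel of $T-Y$, equivalently the sum of its perturbation series. By monotone convergence of forms [RS, Theorem S.16], it is the heat kernel of the Friedrichs extension. Write $q_t=q_t^V$.

The free kernel is a probability density with second moment $3t$. It satisfies
$$q^0_t(x)\le C\lambda^3t^{-3}e^{-|x|/\lambda}\quad(\lambda\ge1,\ t\le\lambda^2),\qquad q_t^0(x)\le Ce^{Ct-|x|}\quad(|x|\ge1).\tag{4.1}$$
For the first bound, shift the Fourier contour using $\operatorname{Re}T(p+ia)\ge T(p)-|a|^2$ for $|a|\le1$, and use $q_t^0(0)\le C(t^{-3}+t^{-3/2})$. The second follows from the Gaussian formula if $\kappa=0$. If $\kappa>0$, it follows from $q^0_t\le te^{t/\kappa^2}\nu$, which is immediate from the explicit kernel [LL, §7.11].

The main external input is the following theorem [BGJP, Theorems 1.1 and 3.1]. For $0<\kappa\le2/\pi$ and $\eta=\eta(\kappa)$, the heat kernel $\tilde q_t$ of $\mathcal L=|p|-\kappa/|x|$ satisfies
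$$\tilde q_t(x,y)\asymp\Big(1+\frac t{|x|}\Big)^{\eta}\Big(1+\frac t{|y|}\Big)^{\eta}\frac t{(t+|x-y|)^4},\qquad \int\tilde q_t(x,y)|y|^{-\eta}dy=|x|^{-\eta}.\tag{4.2}$$

By subordination, $q_t^0\le e^{t/\kappa^2}e^{-t|p|/\kappa}$ as kernels. This comparison passes term by term to the perturbation series, as in [JKS]. Hence, with the origin at $R_\alpha$ and for bounded $t$,
$$q_t^{V_\alpha}(x,y)\le C\Big(1+\frac{\bar t}{|x|}\Big)^{\eta_\alpha}\Big(1+\frac{\bar t}{|y|}\Big)^{\eta_\alpha}\frac{\bar t}{(\bar t+|x-y|)^4},\tag{4.3}$$
where $\bar t=t$. For $\kappa=0$, (4.3) holds with $\bar t=\sqrt t$, by the Gaussian upper bound for Kato class potentials [S]. Since $\int t(t+|x-y|)^{-4}|y|^{-\beta}dy\le C(t+|x|)^{-\beta}$ for $0\le\beta<3$, we obtain
$$\int q_t^{V_\alpha}(x,y)|y|^{-\beta}dy\le C|x|^{-\eta_\alpha}(\bar t+|x|)^{\eta_\alpha-\beta}\qquad(0\le\beta<3-\eta_\alpha).\tag{4.4}$$

**Lemma 5.** There is $\tau\in(0,\frac14]$ with the following properties. For $d(x)>0$ and $0<t\le4\tau\ell(x)^2$:

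(a) $\ \|\omega_x^{-1/2}q_t(x,\cdot)\|_2\le C(\ell(x)^2/t)^3\sqrt{m(x)}$.

(b) $\ \int q_t(x,y)\sqrt{m(y)}\,(1+d(y)^{-1/2})\,dy\le C(\ell(x)^2/t)^{1/2}\sqrt{m(x)}$.

(c) In the setting of Theorem 2, put $\ell=\ell(v)$, $t=\tau\ell^2$ and $k_\xi=e^{-\tau h_\infty}(\xi,\cdot)$. Then, uniformly for bounded $\xi$,
$$\big\|\ell^3e^{-tU(v)}q_t(v+\ell\xi,\,v+\ell\,\cdot)-k_\xi\big\|_2=o(1)\,w_\infty(\xi).$$

*Proof.* We first use Davies's weighted method. For $\chi=\min(\omega_x^{-1/2},n)$ we have $(\chi(y)-\chi(y'))^2\le4|y-y'|^2\chi(y)\chi(y')$. Thus (2.4) and (2.5) give $\operatorname{Re}h[\chi^2f,f]\ge-C\|\chi f\|^2$. Differentiating $\|\chi e^{-th}f\|^2$ and letting $n\to\infty$ yields $\|\omega_x^{-1/2}e^{-th}\omega_x^{1/2}\|\le e^{Ct}$. Also, (2.5) gives $\|e^{-th}\|_{2\to12/5}\le Ct^{-1/2}e^{Ct}$.

Split $V=V'+V''$ into nonnegative parts and write $q'=q^{V'}$. By Duhamel's formula,
$$q_t(x,\cdot)=q'_t(x,\cdot)+r_t,\qquad r_t=\int_0^te^{-(t-s)h}\big[V''q_s'(x,\cdot)\big]ds.$$
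Consequently
$$\varepsilon:=\|\omega_x^{-1/2}r_t\|_2+\|r_t\|_{12/5}\le Ce^{Ct}\sup_{s\le t}\|\omega_x^{-1/2}V''q'_s(x,\cdot)\|_2.$$
The contribution of $r_t$ to (a) and (b) is at most $C\varepsilon$. For (b), use (2.2) and $\sqrt m\,d^{-1/2}\le\sqrt m+d^{-3/2}1_{d\le1}$; the last term is bounded in $L^{12/7}$.

*Case 1: $d(x)\ge2$.* Take $V''=V1_\Omega$ with $\Omega=\{d\le d(x)/2\}$. Then $V'\le C\ell(x)^{-2}$, so $q_s'\le Cq_s^0$ for $s\le t$. On $\Omega$ we have $|x-y|\ge d(x)/2$, and $\|V''\|_2\le C\sqrt{d(x)}$.

By the second bound in (4.1), both $\varepsilon$ and the contribution of $\Omega$ to (b) for $q'$ are at most $Ce^{Ct-d(x)/4}$. Fix $\tau$ so small that this is at most $Ce^{-d(x)/8}$. Off $\Omega$, the weight in (b) is at most $C\sqrt{m(x)}$. This proves (b). The first bound in (4.1), with $\lambda=\ell(x)$, gives (a).

For (c) in the bulk, let $x=v+\ell\xi$. Then $|V'(y)-V(v)|\le C\ell^{-4}(|y-x|+\ell)$ for all $y$. The Feynman–Kac formula gives
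$$\|q'_t(x,\cdot)-e^{tV(v)}q_t^0(x-\cdot)\|_1\le C\int_0^t\!\!\int q_s^0(x-y)|V'(y)-V(v)|\,dy\,ds\le C/\ell.$$
Both kernels are $O(\ell^{-3})$, so the rescaled difference tends to zero in $L^2$. Finally, $t(V-U)(v)\to\tau\mu$ and $\ell^2T(p/\ell)\uparrow p^2/2$. Plancherel's theorem gives (c).

*Case 2: $|x-R_\alpha|$ is bounded.* Take $V''=\sum_{\beta\ne\alpha}V_\beta1_{B(R_\beta,\sqrt L)}$. Then $q_s'=(1+O(L^{-1/2}))\,q_s^{V_\alpha}$. On $\operatorname{supp}V''$ we have $|x-y|\asymp L$, so (4.3) gives
$$\varepsilon\le Cw(x)L^{2}L^{-4}L^{1/4}=o(1)\,w(x).$$
This proves (c) in the core, and (a) follows from (4.3).

For (b), use (4.4) with $\beta=0$ and $\beta=\eta_\alpha+\frac12$. This covers all $y$ outside the unit balls around the other nuclei. On those balls $q'_t\le Cw(x)$ and the weight is integrable. ∎

## 5. Pointwise bounds and continuity

**Proposition 6.** For almost all $(x_1,\dots,x_k)$ lying in a common ball $B_v$,
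$$\rho^{(k)}(x_1,\dots,x_k)\le C_k\prod_im(x_i).$$

*Proof.* We use a semigroup form of the Hoffmann-Ostenhof subsolution inequality [HH]. On vector-valued functions of $X$, the operator $\widetilde H_N-E_N$ is the form sum of three terms: $\sum_{i\le k}h_i$, the operator $H_{N-k}-E_N\ge0$, and a nonnegative multiplication operator. The last two generate contractions for each fixed $X$. Trotter's formula for form sums therefore gives
$$\sqrt{\rho^{(k)}}\le q_t^{\otimes k}\sqrt{\rho^{(k)}}$$
almost everywhere, simultaneously for all rational $t>0$.

Choose such a $t$ in $[\frac12\tau\ell(v)^2,\tau\ell(v)^2]$. By (2.1), Lemma 5(a) applies at each $x_i$. The Cauchy–Schwarz inequality gives
$$\rho^{(k)}(X)\le C\prod_im(x_i)\int\prod_i\omega_{x_i}(y_i)\,\rho^{(k)}(y_1,\dots,y_k)\,dy\le C\prod_im(x_i)\ \mathbb E\prod_i\mathcal N(\omega_{x_i}).$$
Hölder's inequality and Lemma 4 finish the proof. ∎

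On any $\mathcal H_n$, let $W(y)$ be multiplication by $Z^{-1}\sum_j|y-x_j|^{-1}$. Let $W_0(y)$ be the part of this sum with $x_j\in B_y$. Expanding the square and using Proposition 6 with $k=2,3$,
$$\|W_0(y)\Psi(y)\|^2\le\frac{Cm(y)}{Z^2}\Big(1+\int_{B_y}m\Big)\int_{B_y}\frac{m(x)\,dx}{|x-y|^2}\le\frac{Cm(y)}{Z^2d(y)}.\tag{5.1}$$
In the last step we used (2.2) and the following bounds on $B_y$. If $d(y)$ is large, $m\le C\ell(y)^{-3}$. Otherwise $m(x)\le C|x-R_\alpha|^{-2}$, where $R_\alpha$ is the nearest nucleus.

Put $K=H_{N-1}-E_N\ge0$. For $b\ge0$, $t>0$ and almost every $x$, we claim that
$$\Big\|\Psi(x)-e^{-t(K+b)}\!\int q_t(x,y)\Psi(y)\,dy\Big\|\le\int_0^t\!\!\int q_s(x,y)\,\|(W(y)-b)\Psi(y)\|\,dy\,ds.\tag{5.2}$$
Let $0\le f\in L^2(\mathbb R^3)$ and $\varphi\in\mathbb C^2\otimes\mathcal H_{N-1}$. Put $f_s=e^{-s(h+b)}f$ and $\varphi_s=e^{-sK}\varphi$. For $s>0$, the product $f_s\otimes\varphi_s$ lies in the form domain of $\widetilde H_N$, by the $L^{12/5}$ embedding and the Hardy–Littlewood–Sobolev inequality. The eigenvalue equation gives
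$$\frac d{ds}\langle f_s\otimes\varphi_s,\Psi\rangle=\int f_s(y)\,\langle\varphi_s,(W(y)-b)\Psi(y)\rangle\,dy.$$
Integrate in $s$. Since $f$ and $\varphi$ are arbitrary, (5.2) follows.

The same computation with $f_s=e^{-sT}f$ gives
$$\|\Psi(x)-e^{-tK}(q_t^0*\Psi)(x)\|\le\int_0^t(q_s^0*F)(x)\,ds,\qquad F(y)=\|(W(y)-V(y))\Psi(y)\|.$$
Since $W\le W_0+C$, we have $F\le C(1+d^{-2})$, and $F\le C(1+d^{-1})$ if $\kappa=0$. As $t\to0$, the right side tends to zero locally uniformly away from the nuclei, and uniformly if $\kappa=0$. Since $q^0_t*\Psi$ is continuous, so is $\Psi$ on these sets. This proves the continuity of $\rho_Z$ and the first assertion of Theorem 1.

## 6. The mean field and the electron affinity

We use Onsager's smearing of charges. For a configuration $(x_j)$, let $\theta_j$ be the uniform probability density on $B(x_j/L,\ \ell(x_j)/(2L))$. Put
$$\varrho=Z^{-1}\sum_j\theta_j,\qquad g=\varrho-\varrho^{\rm TF},\qquad \Theta=\big\|g*|\cdot|^{-1}\big\|_\infty.$$

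**Proposition 7.** For every $k$ we have $\|\Theta\|_{(k)}\to0$. Moreover, $L(E_N-E_{N+1})\to0$.

*Proof.* Let $D(f)=\frac12\iint f(x)f(y)|x-y|^{-1}$, and let $E^{\rm TF}$ be the Thomas–Fermi energy. The two main theorems of [SSS] cover all $\kappa\in[0,2/\pi]$. After scaling, their leading terms are
$$E_N=\frac ZL\big(E^{\rm TF}+o(1)\big),\qquad 2\operatorname{Tr}\min(h+U,0)=\frac ZL\big(E^{\rm TF}+D(\varrho^{\rm TF})+o(1)\big),$$
where the trace is over $L^2(\mathbb R^3)$.

Let $n\in\{N,N+1\}$. By Newton's theorem and $D(\theta_j)\le CL$, the repulsion in $H_n$ is at least $\frac ZLD(\varrho)-C$. Next,
$$D(\varrho)=D(g)+\int u\varrho-D(\varrho^{\rm TF}).$$
Since $u\ge0$ is continuous and vanishes at infinity, $\int u\theta_j\ge u(x_j/L)-o(1)$ uniformly in $x_j$. Combining these facts with the Pauli principle gives
$$H_n\ge E_N+\frac ZL\big(D(g)-o(1)\big).\tag{6.1}$$
In particular, $\mathbb E D(g)\to0$.

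Let $d_0(x)=\min_\alpha|x-r_\alpha|$. By (2.1), $\varrho(x/L)\le CL^{3/2}\ell(x)^{-3}\mathcal N_x$. Lemma 4 therefore gives $\|g(x)\|_{(k)}\le C_kd_0(x)^{-3/2}$. By Minkowski's integral inequality,
$$Y=\|g\|_{L^{5/3}(d_0\le1)}+\|g\|_{L^3(d_0>1)}$$
has uniformly bounded moments of all orders.

For $0<\epsilon\le1$, split $|x|^{-1}=(|x|^{-1}-\epsilon^{-1})_++\min(|x|^{-1},\epsilon^{-1})$. The second term is the potential of a unit charge on a sphere of radius $\epsilon$. Hölder's inequality, the Cauchy–Schwarz inequality for $D$, and $\|g\|_1\le C$ give
$$\Theta\le C\epsilon^{1/5}Y+C\min\big\{\epsilon^{-1/2}D(g)^{1/2},\ \epsilon^{-1}\big\}.$$
Let $Z\to\infty$ and then $\epsilon\to0$. This proves the first assertion.

For the second, choose a normalized $\varphi$ with $\|(H_{N+1}-E_{N+1})\varphi\|\le L^{-2}$. By (2.6) and (6.1), the expectation of $D(g)$ in $\varphi$ tends to zero.

Fix a large $R$ and a nonzero $f\in C_c^\infty(\{|x|>2R\})$ with $0\le f\le1$. Since $|\int fg|\le C_fD(g)^{1/2}$, the expectation of $\int f\varrho$ tends to $\int f\varrho^{\rm TF}>0$. For large $Z$ we have $\int f\varrho\le Z^{-1}\#\{j:|x_j|\ge2RL\}$. Hence
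$$\liminf\|\chi^{\rm out}(x_1/(RL))\varphi\|>0.$$
Now (2.7) gives $\limsup L(E_N-E_{N+1})\le C/R$. Let $R\to\infty$. ∎

For every $N$-electron configuration, Newton's theorem and (2.1) also give
$$|W(y)-U(y)|\le W_0(y)+\Theta/L.\tag{6.2}$$
If $W$ and $W_0$ are formed from $(x_2,\dots,x_N)$ and $\Theta$ from $(y,x_2,\dots,x_N)$, the same bound holds with an additional term $C/Z$.

## 7. Proof of Theorem 2

Put $\ell=\ell(v)$, $t=\tau\ell^2$ and $b=U(v)$. Note that $\ell^2\le CL$ and $L/Z\to0$. Define
$$f^Z(v+\ell\xi)=\ell^{-3/2}f(\xi),\quad A_Zf=a(f^Z)\psi,\quad \widehat\Psi(\xi)=\ell^{3/2}\Psi(v+\ell\xi),\quad S_Z=e^{-tK}.$$
Both $A_Z$ and $S_Z$ are contractions. We have $A_Zf=\int\overline{f(\boldsymbol\xi)}\,\widehat\Psi(\boldsymbol\xi)\,d\boldsymbol\xi$ and $\langle A_Zf',A_Zf\rangle=\langle f,\gamma_Z^{(1)}f'\rangle$. Write $k_{\boldsymbol\xi}$ for $k_\xi$ with the spin of $\boldsymbol\xi$ attached.

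### Step 1. The interaction acts as a constant

We claim that, uniformly for almost all $\xi$ in a bounded set,
$$\|\widehat\Psi(\boldsymbol\xi)-S_ZA_Zk_{\boldsymbol\xi}\|=o(1)\,w_\infty(\xi).\tag{7.1}$$
By Lemma 5(c), it suffices to show that the right side of (5.2) is $o(1)\sqrt{m(x)}$ at $x=v+\ell\xi$.

By (6.2),
$$|W(y)-b|\le W_0(y)+\Theta'/L,\qquad \Theta'=\Theta+CL/Z+|u(y/L)-u(v/L)|.$$
By (5.1) and Lemma 5(b), the term $W_0$ contributes at most $C\ell^2Z^{-1}\sqrt{m(x)}=o(1)\sqrt{m(x)}$.

Define $\delta$ by $\|\Theta'\Psi(y)\|=\delta(y)\sqrt{\rho_Z(y)}$. Jensen's inequality gives
$$J:=\int\omega_v\rho_Z\delta^{20}\le C\,\mathbb E\big[\mathcal N(\omega_v)(\Theta+L/Z)^{20}\big]+C\int\omega_v\,m\,|u(y/L)-u(v/L)|^{20}dy.$$
The first term tends to zero by Lemma 4 and Proposition 7. The second does so by (2.2), the uniform continuity of $u$, and $\ell/L\to0$.

Since $\omega_x\asymp\omega_v$, Hölder's inequality and Lemma 5(a),(b) give, for $s\le t$,
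$$\int q_s(x,\cdot)\sqrt{\rho_Z}\,\delta\le\Big(\int q_s(x,\cdot)\sqrt{\rho_Z}\Big)^{\frac9{10}}\Big(\|\omega_v^{-1/2}q_s(x,\cdot)\|_2\,J^{1/2}\Big)^{\frac1{10}}\le C\Big(\frac{\ell^2}s\Big)^{\frac34}J^{\frac1{20}}\sqrt{m(x)}.$$
After integration in $s$, the term $\Theta'/L$ thus contributes at most $C(\ell^2/L)J^{1/20}\sqrt{m(x)}$. This proves (7.1).

Integrate (7.1) against a bounded function of compact support. By density,
$$\|A_Zf-S_ZA_Ze^{-\tau h_\infty}f\|\to0\qquad\text{for every }f\in L^2.\tag{7.2}$$

### Step 2. Positive energy states are empty

First, $\ker h_\infty=\{0\}$. This is clear in the bulk and classical for nonrelativistic hydrogen. In the remaining case we use the virial argument.

Suppose $h_\infty\varphi=0$, and put $\varphi_\lambda=\lambda^{3/2}\varphi(\lambda\,\cdot)$. The operator $B_\lambda=\lambda T(p/\lambda)-T(p)$ is bounded, and scaling gives $(h_\infty+B_\lambda)\varphi_\lambda=0$. Hence $\langle\varphi,B_\lambda\varphi_\lambda\rangle=0$. Dividing by $\lambda-1$ and letting $\lambda\to1$ gives
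$$\big\langle\varphi,\big((1+\kappa^2p^2)^{-1/2}-1\big)\varphi\big\rangle=0,$$
so $\varphi=0$.

Iterating (7.2) gives $\limsup\|A_Zf\|\le\|e^{-j\tau h_\infty}f\|$ for every $j$. If $Pf=0$, the right side tends to zero as $j\to\infty$. Thus
$$\|A_Z(1-P)f\|\to0\qquad\text{for every }f\in L^2.\tag{7.3}$$

### Step 3. Negative energy states are filled

Let $f\in C_c^\infty$. Then $Wf^Z\otimes\psi\in L^2$, so $f^Z\otimes\psi\in\operatorname{dom}\widetilde H_{N+1}$. With $\mathcal A$ the projection onto antisymmetric functions,
$$(H_{N+1}-E_N)\,a^*(f^Z)\psi=a^*\big((h+b)f^Z\big)\psi+\mathcal R,\qquad \mathcal R=\sqrt{N+1}\,\mathcal A\big[(W-b)f^Z\otimes\psi\big].$$

The function $\mathcal R$ is $(N+1)^{-1/2}$ times a sum of $N+1$ terms. The $j$-th term vanishes unless $x_j\in\operatorname{supp}f^Z$. Applying Cauchy–Schwarz to the nonzero terms only,
$$\|\mathcal R\|^2\le C\,\mathbb E\Big[\big(1+\mathcal N(\omega_v)\big)\int|f^Z(y)|^2\,|W(y)-b|^2\,dy\Big].$$
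Hardy's inequality gives $\|W_0f^Z\|_{L^2(dy)}\le CZ^{-1}\mathcal N(\omega_v)$. By (6.2), Lemma 4 and Proposition 7,
$$\ell^4\|\mathcal R\|^2\le C\,\mathbb E\Big[\big(1+\mathcal N(\omega_v)\big)\Big(\frac LZ\mathcal N(\omega_v)+\Theta+o(1)\Big)^2\Big]\to0.$$

Also, $\ell^2(h+b)f^Z=(h_\infty f)^Z+o(1)$ in $L^2$, and $\ell^2(H_{N+1}-E_N)\ge-o(1)$ by Proposition 7. Take the inner product with $a^*(f^Z)\psi$. It follows that every weak limit point $\gamma$ of $\gamma_Z^{(1)}$ satisfies
$$\operatorname{Re}\langle f,(1-\gamma)h_\infty f\rangle\ge0.$$

By (7.3), $\gamma=P\gamma P$. Therefore $\gamma h_\infty$ is bounded, and the inequality extends to the form domain of $h_\infty$, which contains $\operatorname{ran}P$.

For $f\in\operatorname{ran}P$, put $f_s=e^{sh_\infty}f$. The function $s\mapsto\langle f_s,(1-\gamma)f_s\rangle$ is nonnegative and nondecreasing, and it tends to zero as $s\to\infty$. So it vanishes, and $\gamma=P$. We conclude that
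$$\gamma_Z^{(1)}\to P\ \text{ weakly},\qquad \|a^*((Pf)^Z)\psi\|\to0\quad\text{for every }f\in L^2.\tag{7.4}$$

### Step 4. Conclusion

For bounded $\xi$, the vectors $k_{\boldsymbol\xi}/w_\infty(\xi)$ form a precompact subset of $L^2$. In the bulk they are translates of a Gaussian. In the core, write
$$k_\xi=\big[e^{-\tau h_\infty/2}(1+|\cdot|)^{-2}\big]\big[(1+|\cdot|)^2e^{-\tau h_\infty/2}(\xi,\cdot)\big].$$
By (4.3), the first factor is a Hilbert–Schmidt operator, and the second is a vector of norm at most $Cw_\infty(\xi)$.

Put $P_{\boldsymbol\xi}=e^{\tau h_\infty}Pk_{\boldsymbol\xi}$. Then $(Pf)(\boldsymbol\xi)=\langle P_{\boldsymbol\xi},f\rangle$ and $P(\boldsymbol\xi,\boldsymbol\xi')=\langle P_{\boldsymbol\xi},P_{\boldsymbol\xi'}\rangle$. Moreover,
$$k_{\boldsymbol\xi}=(1-P)k_{\boldsymbol\xi}+e^{-\tau h_\infty}P_{\boldsymbol\xi}.$$
The limits (7.2)–(7.4) are uniform on precompact sets, so (7.1) becomes
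$$\|\widehat\Psi(\boldsymbol\xi)-A_ZP_{\boldsymbol\xi}\|=o(1)\,w_\infty(\xi).$$
Taking inner products and using (7.4) proves (a) almost everywhere. By the continuity of $\Psi$, the kernel of $P$ has a continuous version, and (a) holds at every stated point.

For (b), consider $\langle\psi,a^*(g_1^Z)\cdots a^*(g_k^Z)\,a(f_k^Z)\cdots a(f_1^Z)\psi\rangle$. By (7.3) and anticommutation, we may replace every $f_i$ and $g_j$ by $Pf_i$ and $Pg_j$, up to $o(1)$. Now anticommute the creation operators to the right and use (7.4). The limit is $\det[\langle f_i,Pg_j\rangle]$.

By (3.1) and Lemma 4, the positive operators $\chi^{\otimes k}\gamma_Z^{(k)}\chi^{\otimes k}$ have bounded trace against $1+\sum_i(|p_i|^{1/2}+|\xi_i|)$. This operator has compact inverse, so the family is precompact in trace norm. This proves (b). ∎

## 8. Proofs of Theorems 3 and 1

### Large distances

Apply Theorem 2 to an atom at the origin. The core case shows that $\rho_Z\to\rho^H_\kappa$ locally uniformly away from zero, so $\rho^H_\kappa$ is continuous there.

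Given $|x_j|\to\infty$, choose $Z_j\ge|x_j|^2$ so large that
$$|\rho_{Z_j}(x_j)-\rho^H_\kappa(x_j)|\le|x_j|^{-2}.$$
Then $|x_j|/Z_j^{2/3}\to0$, so the bulk case applies with centres $x_j$ and $\mu=1$. It gives
$$|x_j|^{3/2}\rho_{Z_j}(x_j)\to\frac2{(2\pi)^3}\big|\{p:p^2<2\}\big|=\frac{2^{3/2}}{3\pi^2}.$$
This proves the first limit in Theorem 3.

The hydrogenic ground state $\varphi_0\ge0$ is bounded below on bounded sets, since $\varphi_0\ge c\,q_1^0*\varphi_0$. Hence $\rho_\kappa^H>0$.

### Short distances

For $\kappa=0$ the limit is $2\sum_n(\pi n^3)^{-1}=2\zeta(3)/\pi$ [HL]. Let $\kappa>0$ and $\eta=\eta(\kappa)$.

We first show that $|x|^\eta\tilde q_t(x,\cdot)$ converges as $x\to0$. Such a limit was obtained in [BJKP]; here is a short proof of what we need. By (4.2),
$$Q_t(x,dy)=|x|^\eta\tilde q_t(x,y)|y|^{-\eta}dy$$
is a Markov semigroup. By scaling, the number
$$a=\limsup_{x,x'\to0}\|Q_t(x,\cdot)-Q_t(x',\cdot)\|,$$
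taken in total variation norm, does not depend on $t$.

By (4.2), $Q_1(x,\{|y|>\Lambda\})\le C/\Lambda$ for $|x|\le1$. Also, the measures $Q_1(y,\cdot)$ with $|y|\le\Lambda$ dominate a common measure of mass $c_\Lambda>0$. Let $\lambda=Q_1(x,\cdot)-Q_1(x',\cdot)$. Its positive and negative parts each have mass at least $\|\lambda\|/2-C/\Lambda$ in $\{|y|\le\Lambda\}$. Hence
$$\|\lambda Q_1\|\le(1-c_\Lambda)\|\lambda\|+2Cc_\Lambda/\Lambda.$$
It follows that $a\le2C/\Lambda$ for all $\Lambda$, so $a=0$. Together with the tail bound in (4.2), this shows that $|x|^\eta\tilde q_t(x,\cdot)$ converges in $L^1\big((1+|y|^{-\eta})dy\big)$.

After scaling, the hydrogenic operator is
$$\sqrt{p^2+1}-1-\kappa/|x|=\mathcal L-1+\sigma*,\qquad \sigma(x)=\frac1{\pi^2|x|^4}-\frac{K_2(|x|)}{2\pi^2|x|^2}.$$
Here $0\le\sigma\le C\min(|x|^{-2},|x|^{-4})$. Since $0<\eta\le1$,
$$\sigma*(1+|\cdot|^{-\eta})\le C(1+|\cdot|^{-\eta/2}).\tag{8.1}$$

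Let $e_n\in[-1,0)$ be the eigenvalues and $\varphi_n$ the eigenfunctions. Consider the $\ell^2$-valued functions $\Phi=(\varphi_n)_n$ and $F=\big((1+e_n)\varphi_n-\sigma*\varphi_n\big)_n$. The quantity $\|\Phi(x)\|^2$ is at most the diagonal of the heat kernel at time one. Hence (4.3) and (8.1) give $\|\Phi(x)\|+\|F(x)\|\le C(1+|x|^{-\eta})$. Since $\mathcal L\Phi=F$,
$$\Phi(x)=\int\tilde q_t(x,y)\Phi(y)\,dy+\int_0^t\!\!\int\tilde q_s(x,y)F(y)\,dy\,ds.\tag{8.2}$$

Multiply by $|x|^\eta$ and let $x\to0$. The $y$-integrals converge, as just shown. The bound (4.4), which also holds for $\tilde q$, allows dominated convergence in $s$. Thus $|x|^\eta\Phi(x)$ has a limit in $\ell^2$.

To see that the limit is nonzero, take the ground state component of (8.2) and drop the term $(1+e_0)\varphi_0\ge0$. The lower bound in (4.2), together with (8.1) and (4.4), gives
$$\lim_{x\to0}|x|^\eta\varphi_0(x)\ge ct^\eta-Ct^{1+\eta/2}\qquad(0<t\le1).$$
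The right side is positive for small $t$. Theorem 3 is proved. ∎

### Proof of Theorem 1

The upper bound was proved in Section 5. For the limit, it suffices to consider arbitrary sequences of ground states and points $|x_Z|\le RL$. After passing to a subsequence, one of two cases occurs.

*Suppose $\xi=x_Z-R_\alpha$ is bounded.* By Theorem 3, $\rho^H_{\kappa z_\alpha}(z_\alpha\xi)\ge c\,w_\infty(\xi)^2$. Theorem 2 and scaling therefore give
$$\rho_Z(x_Z)=(1+o(1))\,z_\alpha^3\rho^H_{\kappa z_\alpha}(z_\alpha\xi)=(1+o(1))\,\rho_Z^{\rm TF}(x_Z)\,G_{\kappa z_\alpha}(z_\alpha\xi).$$
The other factors $G$ tend to one by Theorem 3.

*Suppose $d(x_Z)\to\infty$.* Since $\phi\asymp1/d_0$ on $\{|x|\le R\}$, we may assume that $\ell(x_Z)^2(V-U)(x_Z)\to\mu\in(0,\infty)$. By Theorem 2, $\ell(x_Z)^3\rho_Z(x_Z)\to(2\mu)^{3/2}/(3\pi^2)$. This is also the limit of $\ell(x_Z)^3\rho_Z^{\rm TF}(x_Z)$. All factors $G$ tend to one. ∎

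## Appendix. Domains and existence of ground states

These arguments are standard; compare [LSV]. We include them to cover $\kappa=2/\pi$.

**The form sum is the Friedrichs extension.** This is clear for $\kappa<2/\pi$. In the critical case we must show that $H^{1/2}(\mathbb R^{3n})$ is dense in the form domain $\mathcal Q$ of $\widetilde H_n$. Taking absolute values does not increase the forms, so it suffices to approximate $0\le f\in\mathcal Q$.

Choose real $f_j\in C_c^\infty$ converging to $f$ in the form norm of $\sum h_i$. The functions $f_i^+\wedge f_j^+$ are bounded in that norm and dominated by $f_j^+$. For fixed $j$ they are therefore bounded in $H^{1/2}$, so $f\wedge f_j^+\in H^{1/2}$. The functions $f\wedge f_j^+$ are bounded in $\mathcal Q$ and tend to $f$ in $L^2$, hence weakly in $\mathcal Q$. This gives density.

**Monotonicity and existence.** Take a normalized $\varphi\in\operatorname{dom}H_{n-1}$ and multiply it by $\prod_j(1-\chi^{\rm out}(x_j/\Lambda))$. Add an electron in the dilate of a fixed radial orbital, supported in $3\Lambda\le|x|\le4\Lambda$. Since the supports are disjoint, there are no exchange terms. For large $\Lambda$, (2.4) and Newton's theorem give
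$$E_n-E_{n-1}\le2\|(H_{n-1}-E_{n-1})\varphi\|+\frac{Cn}{\Lambda^2}-\frac{c\,(N-n+1)}{Z\Lambda}.$$
This proves (2.6). It also gives $E_n<E_{n-1}$ if $n\le N$ and $H_{n-1}$ has a ground state.

In that case, take normalized $\varphi_i$ with $\|(H_n-E_n)\varphi_i\|\to0$. This sequence is tight by (2.7) and bounded in $H^{1/4}$ by (2.5). A subsequence therefore converges to a ground state of $H_n$. Induction from $n=0$ gives a ground state of $H_N$.
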